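\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\cc}{\mathbf c}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Sq}{\mathbb S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\me}{\mathrm e}

\title{Brownian motion and spanning forests on supercritical Liouville quantum gravity maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the dyadic square tilings which discretize Liouville quantum gravity with central charge $\cc\in(13,25)$. These random planar maps have uncountably many ends. We prove that random walk reflected off of $\infty$ converges to Brownian motion modulo time parametrization, and that the Tutte embedding converges to the Riemann map.

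We then show that the free uniform spanning forest has infinitely many components when $\cc<16$. This persists for all graded refinements of the tiling, and for this family the value $16$ is sharp: when $\cc>16$, the forest is connected on every sufficiently graded refinement. The scaling limit and the threshold were conjectured by Gwynne and Sung. The main tool for the forest is a deterministic theorem which gives the two-arm exponent $3/4$ across a nearly Euclidean annulus in an arbitrary planar graph.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Random planar maps which approximate Liouville quantum gravity (LQG) with central charge $\cc=1+6Q^2\in(1,25)$ have uncountably many ends, and an ordinary random walk is eventually lost in one of them. Gwynne and Sung \cite{GS} showed how to continue the walk by reflecting it off of $\infty$. They conjectured that the reflected walk converges to Brownian motion under the Tutte embedding \cite[Conjecture 6.7]{GS}. They also conjectured that the free uniform spanning forest (FUSF) is connected for $\cc>16$ and has infinitely many components for $\cc<16$ \cite[Conjecture 6.12]{GS}.

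These conjectures are stated for the loop-decorated maps of \cite{BGS}, and are predicted in \cite[Remark 6.6]{GS} to hold also for the dyadic tilings of Gwynne, Holden, Pfeffer and Remy \cite{GHPR}. We work with the dyadic tilings, for $\cc\in(13,25)$, and prove the following.
\begin{itemize}
\item The reflected walk converges to \textbf{Brownian motion} and the \textbf{Tutte embedding} converges to the conformal embedding (Theorem~\ref{thm-walk}). Apart from the time parametrization, this also answers \cite[Question 6.7]{GHPR} in this range.
\item The \textbf{free uniform spanning forest} has infinitely many components for $\cc<16$, on the original tiling and on all its graded refinements. For $\cc>16$ it is connected on all sufficiently graded refinements (Theorem~\ref{thm-forest}).
\item The \textbf{two-arm exponent} of the uniform spanning tree is $3/4$ across any nearly Euclidean annulus, whatever the graph looks like on either side (Theorem~\ref{thm-arm}).
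\end{itemize}
We know of no earlier result on the scaling limit of random walk, or on the connectivity of the FUSF, for maps in the supercritical phase. The parts of the two conjectures which we do not prove are listed in Section~\ref{sec-open}.

\subsection{The maps}

Fix $Q\in(\sqrt2,2)$, equivalently $\cc\in(13,25)$, and an integer $K\ge0$. Let $h$ be a whole-plane Gaussian free field (GFF), with circle averages $h_r(z)$; see \cite{BP} for background. We normalize it by $h_R(0)=0$, where $R=1000(K+1)$. Our results transfer to other normalizations by absolute continuity. For a square $S$ with side $|S|$ and center $v_S$, let
\[
M_h(S)=|S|^Q\exp\bigl(h_{|S|/2}(v_S)\bigr).
\]
Dyadic squares are closed and have side at most $1$, and $\Sq=[0,1]^2$.

\begin{defn}\label{def-map}
Let $\ep>0$. A dyadic square is \textbf{heavy} if it and all its dyadic ancestors satisfy $M_h>\ep$. A dyadic square $S$ is \textbf{split} if there is a heavy square $S'$ with $|S'|=|S|$ and $|v_S-v_{S'}|_\infty\le K|S|$. The parent of a split square is split. The \textbf{tiles} are the maximal dyadic squares which are not split. The map $\cG^\ep$ has as vertices the tiles in $\Sq$, two tiles being adjacent if they share a segment. The \textbf{singular set} $\Sigma$ consists of the points which lie in heavy squares of every size.
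\end{defn}

For $K=0$ this is the map of \cite{GHPR}. For $K\ge1$ we call it a \textbf{graded refinement}. It has the same singular set, each original tile is cut into finitely many pieces by a scale-invariant rule, and all degrees are at most $8$. The construction is modeled on the balanced quadtrees of mesh generation \cite{BEG}. All edges have unit conductance.

Since $Q>\sqrt2$, the map $\cG^\ep$ is a.s.\ connected and locally finite, and has finitely many \textbf{boundary tiles}, i.e., tiles meeting $\partial\Sq$ (Section~\ref{sec-basic}). For $Q<\sqrt2$ and small $\ep$, a fixed segment meets infinitely many tiles \cite{GHPR}, so for $K=0$ one cannot expect simple random walk to be defined.

\subsection{Scaling limit of the reflected walk and the Tutte embedding}

The random walk reflected off of $\infty$ \cite[Theorem 1.6]{GS} is a recurrent process whose hitting distributions are given by energy-minimizing harmonic functions. We stop it at the first boundary tile. It then traces a continuous curve through the centers of the tiles it visits (Section~\ref{sec-walk}).

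Let $H^\ep$ be the Tutte embedding of \cite[Section 1.6]{GS}, with marked vertices a tile containing the center of $\Sq$ and the tile containing $0$. Thus the boundary tiles are placed on the unit circle according to harmonic measure from the first marked tile, and $H^\ep(S)$ is the expected position at which the reflected walk from $S$ stops. Let $\psi$ be the conformal map from $\Sq$ to the unit disk which takes the center to $0$ and the corner $0$ to $1$.

\begin{thm}\label{thm-walk}
Let $\cc\in(13,25)$ and $K\ge0$. As $\ep\to0$, the following tend to $0$ in probability.
\begin{enumerate}[(i)]
\item The supremum over tiles $S$ of the Prokhorov distance between the conditional law given $h$ of the reflected walk from $S$ and the law of Brownian motion from $v_S$ stopped on $\partial\Sq$, both viewed as curves modulo time parametrization.
\item $\sup_S|H^\ep(S)-\psi(v_S)|$.
\end{enumerate}
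\end{thm}

In particular, under the Tutte embedding the walk converges to a Brownian motion in the disk which is independent of $h$.

The closest earlier result is the invariance principle of Gwynne, Miller and Sheffield \cite{GMS}; see \cite{Hol} for a recent variant. There, compact sets meet finitely many cells, so the walk has no singular set to cross. We borrow from \cite{GMS} the use of a degree moment and of harmonic replacements in dyadic squares. In place of ergodic theory, we combine the subadditive energy of Dal Maso and Modica \cite{DM} with the exact scale invariance of $h$.

\subsection{Phase transition for the free uniform spanning forest}

The FUSF is the weak limit of the uniform spanning trees (UST) of finite connected subgraphs which exhaust the graph. The wired forest (WUSF) is obtained by identifying the vertices outside each subgraph \cite{BLPS}.

\begin{thm}\label{thm-forest}
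Let $\cc\in(13,25)$.
\begin{enumerate}[(a)]
\item Let $\cc<16$ and $K\ge0$. With probability tending to $1$ as $\ep\to0$, the map $\cG^\ep$ is such that its FUSF a.s.\ has infinitely many components.
\item Let $\cc>16$. There is $K_0=K_0(\cc)$ such that for all $K\ge K_0$ and $\ep>0$, the FUSF of $\cG^\ep$ is a.s.\ connected.
\item Let $K\ge0$. With probability tending to $1$ as $\ep\to0$, the map $\cG^\ep$ is transient and its WUSF a.s.\ has infinitely many components.
\end{enumerate}
\end{thm}

Part (c) corresponds to \cite[Conjecture 6.13]{GS}. The explanation of the threshold is the one proposed in \cite{GS}. Branches of the tree have dimension $5/4$, the singular set has dimension $2-Q^2/2$, and the sum exceeds $2$ exactly when $\cc<16$. By contrast, the FUSF of a bounded degree graph properly embedded in a simply connected planar domain is always connected \cite{HN}.

\subsection{The two-arm exponent in nearly Euclidean graphs}

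Let $G$ be a finite connected plane graph; loops and multiple edges are allowed. We choose a point on each edge and in each face, and use it as the position of that edge or face. For an oriented edge $e=(x,y)$ and a function $u$ on vertices, let $du(e)=u(y)-u(x)$. For a function $u^*$ on faces, let $du^*(e)$ be its value to the left of $e$ minus its value to the right. Sums and the norm $\|\cdot\|$ of $\ell^2$ are over unoriented edges.

\begin{defn}\label{def-euc}
The graph $G$ is \textbf{$(\sigma,\delta)$-Euclidean} in a bounded open set $U$ if there are complex functions $\Phi$ on vertices and $\Phi^*$ on faces with the following properties.
\begin{enumerate}[(E1)]
\item Each closed face meeting $U$ has diameter at most $\delta$. On these faces and their vertices, $\Phi^*$ and $\Phi$ are within $\delta$ of the position.
\item $\sum_{e\in U}|\sigma\,d\Phi^*(e)-i\,d\Phi(e)|^2\le\delta$.
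\item $\bigl|\sum_e\phi(e)(p\cdot d\Phi(e))^2-\sigma\int\phi\bigr|\le\delta$ for each unit vector $p$ and each $1$-Lipschitz $\phi$ supported in $U$.
\end{enumerate}
\end{defn}

Let $e=\{a,b\}$ be an edge with $a\ne b$, and let $W$ be a non-empty set of vertices not containing $a$ or $b$. Let $G/W$ be the graph in which $W$ is identified to a point, and define
\[
\theta(e,W)=\PP[\text{the path from $a$ to $b$ in the UST of $G/W$ passes through }W].
\]
This is the probability that the branches from $a$ and $b$ to $W$ are disjoint.

\begin{thm}\label{thm-arm}
Let $\Lambda=10^9$ and $\sigma,\eta>0$. For each sufficiently large $N$ there is $\delta>0$ such that the following holds. Suppose that $G$ is $(\sigma,\delta)$-Euclidean in $\{(\Lambda N)^{-1}<|z|<\Lambda\}$. If $e$ lies inside this annulus, let $W$ and $W'$ be the sets of vertices in $\{|z|>1/N\}$ and $\{|z|>1\}$. If $e$ lies outside it, let them be the sets of vertices in $\{|z|<1\}$ and $\{|z|<1/N\}$. Then
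\[
N^{-3/4-\eta}\,\theta(e,W)\le\theta(e,W')\le N^{-3/4+\eta}\,\theta(e,W).
\]
The same conclusion holds for the dual graph of $G$.
\end{thm}

On $\mathbb Z^2$ the exponent is due to Kenyon \cite{Ken}. Masson \cite{Mas} treated other lattices, and sharp estimates were obtained by Lawler \cite{Law14} and Bene\v s, Lawler and Viklund \cite{BLV}. Convergence of branches to SLE$_2$ on general planar graphs \cite{YY} does not suffice for our purposes, since we must multiply estimates over arbitrarily many scales. This is usually done with a separation lemma, which needs control of the graph down to the lattice scale.

We start from the factorization into a loop term and a spinor term used in \cite{Law14,BLV}, which builds on \cite{Ken,Fom}; see also \cite{BLLP}. The main new point is that the square tiling of \cite{BSST}, applied to a spinor Green's function, can replace the separation lemma.

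\subsection{Open problems}\label{sec-open}

\begin{itemize}
\item We do not prove that the FUSF is connected for $K=0$ and $\cc>16$. There are many singular points along which $M_h/\ep$ stays bounded. Near them the map never becomes fine, and the local exponent need not be exactly $3/4$. We do not know whether this moves the threshold above $16$ for small $K$.
\item For $K\ge1$ the degrees are bounded for all $\cc\in(1,25)$, but our proofs use that almost every line avoids $\Sigma$. The range $\cc\le13$ is open, as is the case $\cc=16$.
\item We prove nothing about the loop-decorated maps of \cite{BGS}.
\end{itemize}

\section{Harmonic functions on nearly Euclidean graphs}

In this section we deduce compactness of harmonic functions, and an invariance principle, from Definition~\ref{def-euc}.

Fix $\sigma$. A sequence $G_n$ is \textbf{asymptotically Euclidean} in $U$ if $G_n$ is $(\sigma,\delta_n)$-Euclidean in $U_n$, where $\delta_n\to0$ and $U_n\uparrow U$. For smooth $f$ we then have $d(f\circ\Phi)(e)=(\nabla f(e)+o(1))\cdot d\Phi(e)$ locally uniformly, and similarly for $\Phi^*$. Hence, for $\phi\in C_c(U)$,
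\begin{equation}\label{eq-energy}
\sum_e\phi\,\bigl(d(f\circ\Phi)\bigr)^2\to\sigma\int\phi|\nabla f|^2,\qquad
\sum_e\phi\,\bigl(d(f\circ\Phi^*)\bigr)^2\to\sigma^{-1}\int\phi|\nabla f|^2 .
\end{equation}
The dual sequence is asymptotically Euclidean with constant $1/\sigma$. Composing $\Phi$ and $\Phi^*$ with a conformal map shows that the notion is conformally invariant. All arguments in this section are local, so they apply also on cylinders and their covers.

\begin{lem}\label{lem-osc}
Suppose that the diameters of the faces of $G_n$ tend to $0$ locally uniformly in $U$. Suppose that each $\chi\in C_c^\infty(U)$ is a uniform limit of functions $\chi_n$ on faces with $\limsup\|d\chi_n\|^2\le C_0\int|\nabla\chi|^2$. Let $u_n$ be functions on vertices whose energy in $U$ is at most $M^2$.
\begin{enumerate}[(i)]
\item If $u_n$ is harmonic in $U$, or a monotone function of such a function, then for $\overline{B_r(z)}\subset U$ and $\rho<r/4$,
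\[
\limsup_n\operatorname{osc}_{B_\rho(z)}u_n\le C(C_0)\,M\,(\log(r/\rho))^{-1/2}.
\]
\item If $u_n$ converges locally uniformly to a continuous $u$ and its energy tends to $0$, then $u$ is locally constant.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho<r$, and let $\chi\in C_c^\infty(B_r(z))$ equal $1$ near $\overline{B_\rho(z)}$. For $s\in(1/3,2/3)$ and large $n$, the boundary of the union of the faces with $\chi_n>s$ contains a cycle in $B_r(z)$ which surrounds $B_\rho(z)$. A given edge $e$ lies on this boundary for a set of $s$ of measure at most $|d\chi_n(e)|$. Averaging over $s$, we find such a cycle along which $\sum|du_n|\le3M\|d\chi_n\|$. Now (i) follows from the maximum principle, with $\chi$ a logarithmic cutoff. In (ii), letting $n\to\infty$ and then $\rho\uparrow r$ shows that $u$ is constant on every small circle.
\end{proof}

\begin{lem}\label{lem-harm}
Let $G_n$ be asymptotically Euclidean in $U$.
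\begin{enumerate}[(i)]
\item \emph{(Harnack inequality.)} Let $A\subset U$ be compact and $\beta>0$. There is $\rho=\rho(\sigma,\beta,\operatorname{dist}(A,\partial U))>0$ such that for large $n$, each non-negative function $u$ which is harmonic in $U$ satisfies $u(x)\le(1+\beta)u(x')$ for all vertices $x,x'\in A$ with $|x-x'|\le\rho$.
\item \emph{(Invariance principle.)} Let $V\Subset U$ have piecewise smooth boundary. Random walk started from $x_n\to z\in V$ and stopped on leaving $V$ converges modulo time parametrization to Brownian motion stopped in the same way.
\item \emph{(Compactness.)} A locally bounded sequence of harmonic functions $u_n$ has locally bounded energy. Along a subsequence it converges locally uniformly to a harmonic function $u$, and $d(u_n-u\circ\Phi)\to0$ locally in $\ell^2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $u$ is harmonic on the support of $\chi$, then testing against $\chi^2u$ and (for $u>0$) against $\chi^2/u$ gives
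\begin{equation}\label{eq-cacc}
\|d(\chi u)\|^2=\sum_{\{x,y\}}u(x)u(y)(d\chi)^2,\qquad
\sum_{\{x,y\}}\Bigl(\chi(x)\sqrt{\tfrac{u(y)}{u(x)}}-\chi(y)\sqrt{\tfrac{u(x)}{u(y)}}\Bigr)^2=\|d\chi\|^2 .
\end{equation}
By \eqref{eq-energy}, cutoffs of bounded energy exist and Lemma~\ref{lem-osc} applies. The second identity bounds the local energy of $\log u$, since $|\sqrt s-1/\sqrt s|\ge|\log s|$. This gives (i). The first identity shows that bounded harmonic functions have locally bounded energy. They therefore have continuous, locally uniform subsequential limits.

Let $f$ be harmonic near a closed disk $B\subset U$, with conjugate $\tilde f$. Let $f_n$ be discrete harmonic in $B$ and equal to $f\circ\Phi$ outside, and let $w_n=f\circ\Phi-f_n$. The gradient of a function on faces is orthogonal to $dw_n$. So by (E2),
\[
\|dw_n\|^2=\bigl\langle d(f\circ\Phi)-\sigma\,d(\tilde f\circ\Phi^*),\,dw_n\bigr\rangle=o(\|dw_n\|).
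\]
By Lemma~\ref{lem-osc}(ii), after adding constants we have $f_n\to f$ locally uniformly in the interior of $B$.

By optional stopping for $f_n$, each subsequential limit of the exit law from a small disk $B_r(z)$, for the walk started from $x_n\to z$, integrates every harmonic polynomial $f$ to $f(z)$. So the limit is uniform on the circle. The chain of successive exit points from disks of radius $r$ thus converges to the corresponding chain for Brownian motion. Both curves are within $O(r)$ of the interpolations of these chains. Brownian motion leaves $\overline V$ immediately after hitting $\partial V$, so (ii) follows.

By (ii), a limit $u$ as in (iii) has the mean value property. Take $f=u$ above. Then $u_n-f_n$ is harmonic and tends to $0$ locally uniformly, so its local energy tends to $0$ by \eqref{eq-cacc}. This proves (iii).
\end{proof}

\section{Homogenization of the tiling}

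The goal of this section is to show that the tiling is nearly Euclidean at large scales and to deduce Theorem~\ref{thm-walk}. After some preliminaries (Section~\ref{sec-basic}), we bound the degrees (Section~\ref{sec-moment}) and show that the effective conductivity converges (Section~\ref{sec-cond}). We then construct $\Phi$ and $\Phi^*$ (Section~\ref{sec-coord}) and pass to the reflected walk (Section~\ref{sec-walk}). Section~\ref{sec-graded} gives a deterministic estimate for large $K$.

\subsection{Basic properties}\label{sec-basic}

Let $D$ be a dyadic square in $\Sq$, or the square $[-3,5]^2$. Repeat Definition~\ref{def-map} with $D$ and its translates by $|D|\mathbb Z^2$ in the role of the unit squares, and keep the tiles in $D$. We call the resulting map $\cG(D)$, so that $\cG^\ep=\cG(\Sq)$. It is determined by $h$ in the disk of radius $R_0|D|/2$ about $v_D$, where $R_0=10(K+1)$.

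A descendant $D'$ of $D$ is \textbf{compatible} with $D$ if each square of side $|D'|$ with center within sup-distance $K|D'|$ of $v_{D'}$ has a parent which is heavy in the construction of $\cG(D)$. In this case $\cG(D')$ is the part of $\cG(D)$ in $D'$.

Gaussian estimates give
\begin{equation}\label{eq-tail}
\PP[M_h(S)>\ep]\le C_\ep|S|^{Q^2/2},\qquad \PP[M_h(S)\le\ep]\le C\ep|S|^{-Q-1/2}.
\end{equation}
By the second bound, with probability $1-O(\ep^{1/10})$ all squares near $D$ of side at least $\ep^{1/10}$ are heavy. All tiles are then small, and descendants of any fixed generation are compatible with $D$.

By the first bound and $Q^2/2>1$, a fixed segment a.s.\ avoids the closed set $\Sigma$. So a.s.\ all dyadic lines avoid $\Sigma$, and both coordinate projections of $\Sigma$ have Lebesgue measure zero. A compact set disjoint from $\Sigma$ is covered by tiles and meets only finitely many of them. Let $\cG_n(D)$ be the subgraph induced by the tiles which meet the boundary of a descendant of $D$ of generation $n$. These graphs are finite and connected, and they increase to $\cG(D)$, which is locally finite.

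We draw an edge $e=\{S,S'\}$ from $v_S$ to $v_{S'}$ through the midpoint of $S\cap S'$. Let $\ell(e)$ and $\bar\ell(e)$ be the smaller and larger of $|S|,|S'|$. Then $\sum_e\ell(e)^2\le4|D|^2$. The inner faces of $\cG(D)$ correspond to the corners of tiles in the interior of $D$. By compactness:
\begin{equation}\label{eq-holes}
\parbox{0.85\textwidth}{If $I\subset\mathbb R$ is open and contains both projections of $\Sigma$, then for large $n$ each face of $\cG_n(D)$ which is not a face of $\cG(D)$ lies in one component of $I\times I$.}
\end{equation}
Here $I$ can have arbitrarily small measure.

We use two standard properties of $h$.

\emph{Scaling.} Let $h^\circ$ have covariance $\log(R_0/|z-w|)$ on the disk of radius $R_0$ about the center of $\Sq$. Since $h$ has covariance $\log(R/|z-w|)$ on $B_R(0)$, rescaling $D$ to $\Sq$ turns $h$ into $h^\circ$ plus an independent Gaussian constant. So, with $L=\log(1/\ep)$, the map $\cG(D)$ has the law of the map built on $\Sq$ from $h^\circ$, with $L$ replaced by $L+\zeta_{|D|}$. Here $\zeta_r$ is an independent Gaussian with mean $Q\log r$ and variance $\log(R/(R_0r))$.

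\emph{Mixing.} For points $z_1,\dots,z_q$ at mutual distance at least $r_0$, the joint law of the fields $h|_{B_r(z_i)}$ is within total variation distance $o(1)$ of a product law as $r\to0$. Indeed, given $h$ outside disjoint disks about the $z_i$, the fields in these disks are independent zero-boundary GFFs plus harmonic functions. On $B_r(z_i)$, such a harmonic function agrees with a compactly supported function of Dirichlet energy $o(1)$, and the Cameron--Martin theorem applies.

Given $\sigma$, we call $D$ \textbf{$\delta$-good} if for all large $n$ the graph $\cG_n(D)$, rescaled to $\Sq$, is $(\sigma,\delta)$-Euclidean in $(1/4,3/4)^2$.

\begin{prop}\label{prop-good}
There is $\sigma=\sigma(Q,K)\in(0,\infty)$ such that for all $D$ and $\delta>0$, the probability that $D$ is $\delta$-good tends to $1$ as $\ep\to0$.
\end{prop}

\subsection{A moment bound}\label{sec-moment}

Let $Y(D)=|D|^{-2}\sum_e\bar\ell(e)^2$, the sum being over the edges of $\cG(D)$. An \textbf{$m$-seam} is an edge whose two tiles do not lie in a common descendant of generation $m$.

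\begin{lem}\label{lem-moment}
There are $p>1$ and $\alpha>0$ such that $\EE[Y(D)^p]\le C$ for all $D$ and all $\ep>0$. The same holds for $h^\circ$ and $D=\Sq$. For fixed $D$ and $m$, the expected sum of $\bar\ell(e)^2$ over $m$-seams is $O(\ep^\alpha)$.
\end{lem}

\begin{proof}
Let $n(S)$ be the number of neighbors of a tile $S$ which are no larger than $S$. It suffices to prove, for $h^\circ$ and $\Sq$, that
\begin{equation}\label{eq-moment}
\sup_\ep\EE\Bigl[\sum_{\text{tiles }S}|S|^2n(S)^p\Bigr]<\infty .
\end{equation}
The first claim then follows by scaling and Jensen's inequality. The second follows from H\"older's inequality, since the tiles which meet the grid of generation $m$ have expected area $O(\ep^{1/10})$.

Suppose $K\ge1$. If a tile $S$ had a neighbor of side at most $|S|/4$, this neighbor would have a split ancestor of side $|S|/2$ next to $S$. The heavy square responsible for the split has a heavy parent, with center within sup-distance $(K/2+1)|S|$ of $v_S$. This distance is a multiple of $|S|$, hence at most $K|S|$, so $S$ would be split. Thus adjacent tiles differ in size by a factor of at most $2$, and $n(S)\le8$.

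Suppose $K=0$. For a dyadic square $S\subsetneq\Sq$ with parent $\hat S$, let $\hat n(S)$ count the dyadic squares $P$ meeting $\partial S$ with $|P|\le2|S|$ and $M_h(P)>M_h(S)$. If $S$ is a tile, the parent of each neighbor counted by $n(S)$ is such a square. So $n(S)\le4\hat n(S)$. There are $O(2^j)$ squares $P$ of side $2^{-j}|S|$ meeting $\partial S$, and each is counted with probability $O(2^{-jQ^2/2})$. Their contribution has $L^{p'}$ norm $O(2^{j(1-Q^2/(2p'))})$. Hence $\hat n(S)\in L^{p'}$ for $1\le p'<Q^2/2$.

Let $Z_S=h^\circ_{4|S|}(v_S)+Q\log|S|$, and let $X_S$ be the larger of $|\log M_h(S)-Z_S|$ and $|\log M_h(\hat S)-Z_S|$. The pair $(\hat n(S),X_S)$ is determined by the field in $B_{4|S|}(v_S)$ modulo constants. So it is independent of $Z_S$, and its law does not depend on $S$. If $S$ is a tile then $M_h(S)\le\ep<M_h(\hat S)$, so $|Z_S-\log\ep|\le X_S$.

As the generation of $S$ varies, the laws of $Z_S$ are the marginals of a Gaussian random walk with drift $-Q\log2$. Its expected number of visits to an interval of length $2x$ is at most $C(1+x)$. The expectation in \eqref{eq-moment} is therefore at most $C\,\EE[\hat n(S)^p(1+X_S)]$, which is finite for $1<p<Q^2/2$.
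\end{proof}

\subsection{Convergence of the effective conductivity}\label{sec-cond}

Define a symmetric matrix $\nu(D)$ by
\[
p\cdot\nu(D)p=|D|^{-2}\min\bigl\{\|du\|^2:\ u(S)=p\cdot v_S\text{ for the tiles $S$ of $\cG(D)$ meeting }\partial D\bigr\}.
\]
The minimizer exists and is linear in $p$ \cite[Proposition 1.3]{GS}. We have $\nu(D)\le2Y(D)\,\mathrm{Id}$. The corresponding minima on $\cG_n(D)$ increase to this one, by restriction and Fatou's lemma.

\begin{lem}\label{lem-nu}
There is $\sigma\in(0,\infty)$ such that $\nu(D)\to\sigma\,\mathrm{Id}$ in $L^1$ as $\ep\to0$, for every $D$.
\end{lem}

\begin{proof}
Gluing the minimizers in the descendants $D'$ of generation $m$ gives
\begin{equation}\label{eq-sub}
\nu(D)\le4^{-m}\sum_{D'}\nu(D')+\mathcal E\,\mathrm{Id},\qquad \EE[\mathcal E]=O(\ep^\alpha).
\end{equation}
The error $\mathcal E\ge0$ accounts for the seams and for the event that compatibility fails. Its bound follows from Lemma~\ref{lem-moment}, after decreasing $\alpha$.

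\medskip\noindent\emph{Step 1: convergence of the mean.}
By the symmetries of the square, the mean of $\nu(\Sq)$ for $h^\circ$ is $F(L)\,\mathrm{Id}$ for a bounded function $F$. By scaling, $\EE[\nu(D)]=F_{|D|}(L)\,\mathrm{Id}$, where $F_r(L)=\EE[F(L+\zeta_r)]$. Let $\xi$ be Gaussian with mean $-Q\log2$ and variance $\log2$. Then \eqref{eq-sub} with $m=1$ gives
\[
F_1(L)\le\EE[F_1(L+\xi)]+O(\me^{-\alpha L}).
\]
Let $k(s)=\PP[\xi\le s]-1_{s\ge0}$ and $A(L)=\int k(s)F_1(L+s)\,ds$. The function $A$ is bounded, and $A'(L)=F_1(L)-\EE[F_1(L+\xi)]\le O(\me^{-\alpha L})$. So $A$ converges as $L\to\infty$.

The Fourier transform of $k$ has modulus $|1-\EE\me^{i\omega\xi}|/|\omega|$, and equals $Q\log2$ at $\omega=0$. Hence $A$ is the convolution of $F$ with an integrable kernel whose Fourier transform has no zeros. Wiener's Tauberian theorem states that if such a convolution of a bounded function converges at $+\infty$, then the convolutions with all probability densities converge to a common limit. Thus $F_r(L)\to\sigma$ for a constant $\sigma$ which does not depend on $r$.

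\medskip\noindent\emph{Step 2: concentration.}
The two sides of \eqref{eq-sub} have the same limiting mean, so their difference tends to $0$ in $L^1$ for each $m$. The matrices $\nu(D')$ are bounded in $L^p$. By mixing, any two of them at distance at least $r_0$ are nearly independent for large $m$, uniformly in $\ep$. Truncation and a variance bound show that their average is within $o_m(1)$ of its mean in $L^1$, uniformly in $\ep$. Let $\ep\to0$ and then $m\to\infty$.

\medskip\noindent\emph{Step 3: positivity.}
Almost every horizontal line avoids $\Sigma$, and so gives a finite path across $\cG(\Sq)$. Averaging over lines, the minimizer for $p=(1,0)$ satisfies $1-\max_S|S|\le\sum_e\ell(e)|du(e)|\le2\|du\|$. So $\sigma\ge1/4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-good}}\label{sec-coord}

\noindent\emph{Step 1: reduction to a deterministic sequence.}
Suppose that the proposition fails, and rescale $D$ to $\Sq$. We pass to a subsequence of $\ep$ along which the limits proved above hold a.s., and use the tightness of $Y(D)$. This yields a deterministic sequence of tilings, none of them $\delta$-good, along which $Y(D)$ is bounded and the largest tile size tends to $0$. Moreover, each fixed descendant $D'$ is eventually compatible, $\nu(D')\to\sigma\,\mathrm{Id}$, and the sum of $\bar\ell^2$ over $m$-seams tends to $0$ for each $m$.

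In the $j$th tiling, choose $G_j=\cG_{n_j}(D)$ which is not $(\sigma,\delta)$-Euclidean in $(1/4,3/4)^2$. We take $n_j$ so large that the minima computed in $G_j$ also tend to $\sigma\,\mathrm{Id}$ and, by \eqref{eq-holes}, the diameters of the inner faces tend to $0$. We will show that $G_j$ is asymptotically Euclidean in $(0,1)^2$, which is a contradiction.

\medskip\noindent\emph{Step 2: the function $\Phi$.}
Let $\Phi^m$ equal $v:S\mapsto v_S$ on the tiles which meet the grid of generation $m$, and be harmonic on the rest of $G_j$. By the maximum principle, $|\Phi^m-v|\le2^{1-m}$. In each $D'$ of generation $m$, harmonicity gives
\[
\sum_{e\subset D'}d\Phi^m\otimes dv=\sum_{e\subset D'}d\Phi^m\otimes d\Phi^m\to\sigma|D'|^2\,\mathrm{Id}.
\]
The seams are negligible, so $\|d\Phi^m\|^2\to2\sigma$ for every $m$. Hence $\|d(\Phi^m-\Phi^0)\|^2=\|d\Phi^m\|^2-\|d\Phi^0\|^2\to0$. Since $\|dv\|$ is bounded, we get for continuous $\phi$ that
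\begin{equation}\label{eq-flux}
\sum_e\phi\,d\Phi^0\otimes d\Phi^0\to\sigma\,\mathrm{Id}\int\phi,\qquad
\sum_e\phi\,d\Phi^0\otimes dv\to\sigma\,\mathrm{Id}\int\phi .
\end{equation}
Let $\Phi=\Phi^{m_j}$, where $m_j\to\infty$ so slowly that $\|d(\Phi-\Phi^0)\|\to0$. Then $\Phi$ tends to the identity and satisfies (E3).

\medskip\noindent\emph{Step 3: the function $\Phi^*$.}
The function $\Phi^0$ is harmonic away from the outer face, so there is $\Phi^*$ on the inner faces with $\sigma\,d\Phi^*=i\,d\Phi^0$. This gives (E2). Away from the boundary, $\Phi^*$ is harmonic on the dual graph and has bounded energy. Apply Lemma~\ref{lem-osc} to the dual graph, with cutoffs $\chi\circ\Phi$. After subtracting constants, $\Phi^*$ has continuous locally uniform subsequential limits $\Psi$.

Let $\phi\in C_c^\infty((0,1)^2)$, and view $\Phi^*$ as constant on each face. Stokes' theorem on each face gives, for $k=1,2$,
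\[
\int\Phi^*\,d\phi\wedge dx_k=\sum_ed\Phi^*(e)\int_e\phi\,dx_k
=\frac i\sigma\sum_ed\Phi^0(e)\bigl(\phi(e)\,dv_k(e)+O(\bar\ell(e)^2)\bigr).
\]
By \eqref{eq-flux}, this tends to $i^k\int\phi=\int z\,d\phi\wedge dx_k$. So $\Psi(z)-z$ is constant, and (E1) holds after normalizing $\Phi^*$. \qed

\subsection{Proof of Theorem~\ref{thm-walk}}\label{sec-walk}

We use two facts about the reflected walk $X$. It hits each non-empty finite set \cite[Theorem 1.6]{GS}. Also, for fixed $m$, any finite initial segment of the sequence of vertices of $\cG_m(\Sq)$ visited by random walk on $\cG_n(\Sq)$ converges in total variation, as $n\to\infty$, to the corresponding segment for $X$ \cite[Lemma 4.1]{GS}.

Call the polygonal curve through the centers of these vertices, stopped at the boundary, the $m$-skeleton. Between two visits to $\cG_m(\Sq)$, a path stays in one dyadic square of side $2^{-m}$. So the walk on $\cG_n(\Sq)$ and all its finer skeletons are within $2^{1-m}$ of its $m$-skeleton, as curves modulo time parametrization. It follows that the skeletons of $X$ converge as $m\to\infty$. Their limit is the curve traced by $X$, and it is also the limit in law of the stopped walks on $\cG_n(\Sq)$.

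Apply Proposition~\ref{prop-good} to $D=[-3,5]^2$, whose middle part $(-1,3)^2$ contains $\Sq$. Any sequence $\ep\to0$ has a subsequence along which, a.s., $\Sq$ is eventually compatible with $D$, the tile sizes tend to $0$, and $D$ is $\delta_\ep$-good with $\delta_\ep\to0$. Choose arbitrary starting tiles. Then choose $n=n_\ep$ so large that the finite graph is $(\sigma,\delta_\ep)$-Euclidean and the law of its stopped walk is within $o(1)$ of the law of $X$. Lemma~\ref{lem-harm}(ii) now gives (i).

By (i), harmonic measure from the marked tile converges to Brownian harmonic measure on $\partial\Sq$, which has no atoms. So $H^\ep(S)-\psi(v_S)\to0$ uniformly over boundary tiles. Both $H^\ep$ and $\psi$ are expectations of their boundary values, so a second application of (i) gives (ii). \qed

\subsection{Graded tilings near singular points}\label{sec-graded}

\begin{lem}\label{lem-graded}
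For each $\delta>0$ there is $K_0$ such that for $K\ge K_0$ and $\ep>0$, a.s.\ the following holds. If $z\in\Sigma$ and $B_{4r}(z)\subset\Sq$, then $r^{-1}(\cG_n(\Sq)-z)$ is $(1,\delta)$-Euclidean in the unit disk for all large $n$.
\end{lem}

\begin{proof}
A tile $S$ is at sup-distance at least $K|S|$ from each heavy square of its size, hence from $z$. So the tiles meeting $B_{2r}(z)$ have side at most $2r/K$.

Call an edge irregular if its tiles $S,S'$ have sides $2s$ and $s$. Say that $S'$ is to the right of $S$. The parent of $S'$ is split and $S$ is not, so the heavy square responsible lies exactly $K$ columns to the right of this parent. Hence the parent and the next $2K$ squares to its right are split. Consider the row of $K$ squares of side $s$ which starts with $S'$ and runs to the right. None of them is split, since otherwise a heavy square of side $2s$ would be at distance less than $2Ks$ from $S$. So they are all tiles. Rows which arise from different irregular edges with the same direction are disjoint. Therefore $\sum\ell(e)^2\le Cr^2/K$, summed over irregular edges in $B_r(z)$.

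Let $\Phi(S)=v_S$, and let $\Phi^*$ send each inner face of $\cG^\ep$ to its corner. On the edges which are not irregular, $d\Phi^*=i\,d\Phi$, and $d\Phi$ is an axis-parallel vector of length $\ell(e)$. So after rescaling, (E1)--(E3) hold for the infinite graph with error $O(1/K)$.

To pass to $\cG_n(\Sq)$, take $I$ as in \eqref{eq-holes} and compose $\Phi^*$ with $x+iy\mapsto\int_0^x1_{I^c}+i\int_0^y1_{I^c}$. This map is constant on each component of $I\times I$, so we obtain a function on the faces of $\cG_n(\Sq)$ for large $n$. Since $\sum\ell(e)^2<\infty$, dominated convergence shows that the errors caused by this change and by the omitted edges vanish as $n\to\infty$ and then $|I|\to0$.
\end{proof}

\section{The two-arm exponent}

In this section we prove Theorem~\ref{thm-arm}. In Section~\ref{sec-formula} we write $\theta$ as the product of a loop term and the area of a convex set. In Sections~\ref{sec-loops} and~\ref{sec-spinors} we show that across the annulus these change by factors of about $N^{1/4}$ and $N^{-1}$, respectively.

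We first record a monotonicity property. In the UST, an increasing event is negatively correlated with the presence of an edge on which it does not depend \cite[Theorem 4.6]{LP}. So identifying vertices makes such an event less likely. Apply this to the event that $a$ and $b$ are joined by a tree path avoiding $W$. We find that $\theta(e,W)$ is increasing in $W$, and that for the UST $\cT$ of $G$,
\begin{equation}\label{eq-mono}
\PP\bigl[\text{the $\cT$-path from $a$ to $b$ meets }W\ \big|\ \text{the edges of $\cT$ with both ends in }W\bigr]\le\theta(e,W).
\end{equation}

\subsection{A determinantal formula}\label{sec-formula}

Assume that $W$ is connected, so that $G/W$ is a graph on the sphere with a vertex $v_W$. Let $\Omega$ be the set of the other vertices. We call the edges from $\Omega$ to $W$ \textbf{boundary edges}. Let $o$ be a point of a face, next to the midpoint of $e$. Consider the double cover of the sphere branched over $o$ and $v_W$, with deck transformation $\tau$. We fix a lift of $e$, and call its ends $a$ and $b$.

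A \textbf{spinor} is a real function $u$ with $u\circ\tau=-u$, defined on the lifts of $\Omega$ and having a separate boundary value at the end of each lifted boundary edge. Let
\[
\cZ(W)=\{(u(a),u(b)):\ u\text{ a spinor which is harmonic on $\Omega$, with boundary values in }[-1,1]\}.
\]
The random walk loop measure gives a rooted loop its transition probability divided by its length. Let $\mu(W)$ be the mass of the \textbf{odd} loops in $\Omega$, i.e., those whose lifts are not closed. The following is a variant of the identities in \cite{Law14,BLV}.

\begin{lem}\label{lem-formula}
$\theta(e,W)=\frac14\exp(2\mu(W))\operatorname{Area}\cZ(W)$.
\end{lem}

\begin{proof}
Draw a simple cut from $o$ to $v_W$ which avoids the other vertices, and give each path the sign $(-1)^{\#\text{crossings}}$. Number the boundary edges in cyclic order around $v_W$, starting from the cut. Let $H_i\in\mathbb R^2$ have as coordinates the expected signs of the walks from $a$ and from $b$, restricted to the event that they first reach $v_W$ by edge $i$. Up to the signs of the coordinates, $\cZ(W)$ is the Minkowski sum of the segments $[-H_i,H_i]$. So its area is $4\sum_{i<j}|\det(H_i,H_j)|$.

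Let $\Delta_A$ and $\Delta_A^-$ be the Laplacian and the signed Laplacian restricted to a vertex set $A$. Fomin's identity \cite{Fom}, together with the formula for the weight of a loop erasure, both valid for signed weights \cite{Law18}, states that
\[
\det(H_i,H_j)=\sum_{\gamma,\gamma'}\pm\operatorname{sign}(\gamma)\operatorname{sign}(\gamma')\,\frac{\det\Delta^-_{\Omega\setminus(\gamma\cup\gamma')}}{\det\Delta^-_\Omega}.
\]
Here $\gamma,\gamma'$ are simple paths from $a,b$, disjoint in $\Omega$, which end with the edges $i,j$ (sign $+$) or $j,i$ (sign $-$).

The paths $\gamma,\gamma'$ and the edge $e$ form a Jordan curve. The cut starts on a fixed side of it. For $i<j$, the side from which the cut arrives at $v_W$ is determined by whether $\gamma$ ends with $i$ or with $j$, and it differs in the two cases. So $\pm\operatorname{sign}(\gamma)\operatorname{sign}(\gamma')$ is the same in all terms and for all $i<j$.

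A loop which avoids $\gamma\cup\gamma'$ is even. So the numerator equals $\det\Delta_{\Omega\setminus(\gamma\cup\gamma')}$, which is the number of spanning trees of $G/W$ containing $\gamma\cup\gamma'$. Therefore
\[
\sum_{i<j}|\det(H_i,H_j)|=\theta(e,W)\,\det\Delta_\Omega/\det\Delta^-_\Omega .
\]
Expanding the logarithms of the determinants in loops gives $\det\Delta^-_\Omega/\det\Delta_\Omega=\exp(2\mu(W))$.
\end{proof}

From now on we use cylinder coordinates $t+iy$, with $y\in\mathbb R/2\pi\mathbb Z$. We fix a large $T$ and a sequence $G_n$ which is asymptotically Euclidean in $\{-10<t<T+10\}$, with $e$ in $\{t<-10\}$. For $s\in\{0,T\}$, there is a cycle around the cylinder in $\{s<t<s+o(1)\}$. Let $W_s$ be the component containing this cycle of the subgraph induced on $\{t>s\}$. It contains all vertices beyond the cycle. Let $\Omega_s$ be its complement. Constants $C$ depend only on $\sigma$, and all statements are for $n$ large depending on $T$.

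\subsection{Odd loops}\label{sec-loops}

The next lemma is related to the convergence of loop soups on planar graphs \cite{Pan}. We give a direct proof.

\begin{lem}\label{lem-loops}
We have $|\mu(W_T)-\mu(W_0)-T/8|\le o(T)$, where the bound $o(T)$ depends only on $T$ and $\sigma$.
\end{lem}

\begin{proof}
Suppose that a rule which commutes with re-rooting marks $j$ times on each loop in some set. Then the mass of the set is $1/j$ times the sum of the transition probabilities of those loops in the set which are rooted at a marked time.

\medskip\noindent\emph{Step 1: loops in a band.}
Let $I\subset(-5,T+5)$ be an interval of length $l$, and let $m_k(I)$ be the mass of the loops in $\{t\in I\}$ which wind $k\ge1$ times around the cylinder. Lift such a loop periodically to the universal cover, and mark the first entrances to the sets $\{y\ge2\pi j\}$, $j\in\mathbb Z$. There are $k$ marks per period. Hence
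\[
m_k(I)=\frac1k\sum_xP_k^I(x,x+2\pi ik),
\]
where $P_k^I(x,x')$ is the probability that the walk from $x$ first enters $\{y\ge2\pi k\}$ at $x'$, without leaving $\{t\in I\}$. Only vertices $x$ with $y=o(1)$ contribute.

Let $J$ be a short interval in the interior of $I$. For $x$ with $t\in J$, the Harnack inequality lets us replace the first argument by a fixed vertex, with small relative error. The sum over these $x$ then becomes an exit probability, which converges by the invariance principle. So the part of the sum over a compact subinterval converges to the integral over it of the diagonal of the Poisson kernel of the half-strip, which is
\[
\frac2l\sum_{j\ge1}\me^{-2\pi^2jk/l}\sin^2(j\pi t/l)\qquad\text{if }I=(0,l).
\]
Exhausting $I$ gives a lower bound. For an upper bound, use $P_k^I\le P_k^{I'}$, where $I'$ is $I$ extended by $1$ at each end. Thus all subsequential limits of $m_k(I)$ lie between $\lambda_k(l)$ and $\lambda_k(l+2)$, where
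\[
\lambda_k(l)=\frac1{k(\me^{2\pi^2k/l}-1)} .
\]
By the Harnack inequality, $m_k(I)$ is also at most $C(T)$ times the largest probability of reaching $\{y\ge2\pi k\}$ from $y=o(1)$ inside $\{t\in I'\}$. This decays exponentially in $k$, uniformly in $n$, so we may sum over $k$. Negative winding numbers contribute equally. By dominated convergence, as $l\to\infty$,
\[
\frac2l\sum_{k\ge1\text{ odd}}\lambda_k(l)\to\frac1{\pi^2}\sum_{k\ge1\text{ odd}}k^{-2}=\frac18 .
\]

\medskip\noindent\emph{Step 2: crossing loops.}
Consider the loops in $\Omega_T$ which visit both $\{t\le-2\}$ and $\{t\ge0\}$. Let $P(x,x')$ be the probability that the walk from $x$ visits $\{t\ge0\}$, then $\{t\le-2\}$, and then first enters $\{t\ge-1\}$ at $x'$, all before hitting $W_T$. Marking these entrances shows that the loops have mass $\sum_j\operatorname{tr}(P^j)/j$. The function $P^j(\cdot,x')$ is harmonic near $\{t=-1\}$, so $\operatorname{tr}(P^j)\le C\sum_{x'}P^j(x_0,x')$ for a fixed $x_0$ near this circle. From $t=o(1)$, the probability of hitting $W_T$ before $\{t\le-2\}$ tends to $2/(T+2)$. So $\operatorname{tr}(P^j)\le C(1-1/T)^j$, and the mass is at most $C\log T$.

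\medskip
The difference $\mu(W_T)-\mu(W_0)$ counts all odd loops in $\{1<t<T\}$. Each loop that it counts either lies in $\{-2<t<T+1\}$ or is a crossing loop. This proves the lemma.
\end{proof}

\subsection{Spinors}\label{sec-spinors}

\begin{lem}\label{lem-upper}
$\cZ(W_T)\subset C\me^{-T/2}\cZ(W_0)$.
\end{lem}

\begin{proof}
Let $u_n$ be harmonic spinors on $\Omega_T$ with $|u_n|\le1$. It suffices to bound by $C\me^{-T/2}$ the values on $\{t=0\}$ of each subsequential limit $u$. Let $M(s)=\max_{t=s}|u|$. Since $|u_n|$ is subharmonic on all of $\Omega_T$, the function $M$ is non-decreasing. Since $u$ changes sign under $y\mapsto y+2\pi$, its Fourier series has only half-integer frequencies. Hence
\[
M(s)\le C\me^{-s/2}M(0)+C\me^{-(T-s)/2},\qquad1\le s\le T-1 .
\]
Choose $s$ with $C\me^{-s/2}\le1/2$, and use $M(0)\le M(s)$.
\end{proof}

The reverse inclusion is the step which takes the place of a separation lemma.

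\begin{lem}\label{lem-lower}
$\cZ(W_0)\subset C\me^{T/2}\cZ(W_T)$.
\end{lem}

\begin{proof}
Both sets are convex and symmetric, so it suffices to compare their support functions $\mathfrak s_0$ and $\mathfrak s_T$. Let $\lambda=\lambda(n)\in\mathbb R^2\setminus\{0\}$ satisfy $\mathfrak s_T(\lambda)\le1$. We must show that $\mathfrak s_0(\lambda)\le C\me^{T/2}$.

Let $g$ be the spinor on $\Omega_T$ with zero boundary values which has sources of strengths $\lambda_1,\lambda_2,-\lambda_1,-\lambda_2$ at $a,b,\tau a,\tau b$ and is harmonic elsewhere. By Green's identity, $\mathfrak s_T(\lambda)$ is the sum of $|dg|$ over the boundary edges of $G/W_T$.

\medskip\noindent\emph{Step 1: a square tiling.}
On the double cover of $G/W_T$, the function $g$ is also harmonic at $v_{W_T}$, since it is odd. The vertices $a,b,\tau a,\tau b$ lie in this cyclic order on the face containing $o$, so those with a positive source are consecutive. Inside this face, join them to a new vertex, and join their images under $\tau$ to a second new vertex. Give the new vertices potentials $\pm V$ with $V>\max|g|$, and choose the new conductances so that the new edges supply the sources. We obtain a planar network with one source and one sink, on a common face.

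Cut this face in two by a curve from the source to the sink through $o$. There is then a function $g^*$ on faces whose differences are the currents, and we normalize it to be odd. Assign to an edge with ends $x,x'$ and faces $f,f'$ the \textbf{box} $[g(x),g(x')]\times[g^*(f),g^*(f')]$. The theorem of Brooks, Smith, Stone and Tutte \cite{BSST} (see also \cite[Chapter 6]{Lov}) says that the boxes have disjoint interiors and fill a rectangle. Moreover, the boxes crossed in succession by a generic axis-parallel segment belong to the edges of a path or of a dual path. The box of an original edge is a square of side $|dg|$, and $\tau$ acts on boxes by $w\mapsto-w$.

The boxes of the edges at any vertex form a connected set. Those of the lifted boundary edges form a symmetric connected set, and their sides sum to at most $2$. So they lie in $[-1,1]^2$.

\medskip\noindent\emph{Step 2: an a priori bound.}
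We claim that for $0\le l\le T+5$,
\begin{equation}\label{eq-doubling}
|g|+|g^*|\le\me^{C(l+1)}\qquad\text{on }\{T-l\le t<T\}.
\end{equation}
Suppose that the box of an edge in this region contains a point of sup-norm $\rho>1$. Join this edge to a boundary edge by a path in $\{t\ge T-l-1/2\}$. By connectedness, for almost every $s\in(1,\rho)$ the ring $\partial[-s,s]^2$ passes through an interior point $w$ of the box of an edge $e'$ in $\{t\ge T-l-1\}$.

Follow the ring from $w$ until it reaches $-w$ or leaves the rectangle. This gives a chain of edges made of at most three paths or dual paths, which uses no boundary edge. The chain ends at $\tau e'$, which is at distance $2\pi$ from $e'$, or next to the face containing $o$. Stop it when it first reaches distance $1$ from $e'$. With $\omega=|d\Phi|+|d\Phi^*|$, the sum of $\omega$ over the distinct edges of the stopped chain is at least $1/3-o(1)$. These edges lie in the band $\{T-l-3\le t\le T+1\}$.

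Suppose that $s\in[2^j,2^{j+1}]\subset[1,\rho]$. The ring crosses a bounded number of boxes of side at least $2^{j-1}$, and $\omega=o(1)$ uniformly, so we may discard these. Let $E_j$ be the set of edges in the band whose boxes have side less than $2^{j-1}$ and meet $\{2^j\le|w|_\infty\le2^{j+1}\}$. A box of side $|dg|$ meets the ring for a set of $s$ of measure at most $|dg|$. The boxes of $E_j$ lie in a square of side $5\cdot2^j$. Integrating over $s$ therefore gives
\[
\frac{2^j}4\le\sum_{E_j}|dg|\,\omega\le5\cdot2^j\Bigl(\sum_{E_j}\omega^2\Bigr)^{1/2}.
\]
Each edge belongs to at most three of the sets $E_j$. By (E2) and (E3), the sum of $\omega^2$ over the band is at most $C(l+1)$. So there are at most $C(l+1)$ values of $j$, which proves \eqref{eq-doubling}.

\medskip\noindent\emph{Step 3: the limit is univalent.}
By \eqref{eq-doubling} and Lemma~\ref{lem-harm}(iii), along a subsequence $g$ and $g^*$ converge on the double cover of $\{-5<t<T\}$ to harmonic functions $g_\infty$ and $g^*_\infty$, with strong convergence of gradients. From $dg^*=dg$, (E2) and (E3), we get $\nabla g_\infty^*=i\sigma\nabla g_\infty$. So $f=g_\infty+ig^*_\infty/\sigma$ is holomorphic, and $F=(g_\infty,g^*_\infty)$ has Jacobian $\sigma|\nabla g_\infty|^2$.

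Let $O\subset\mathbb R^2$ be open. The edges in a compact subset of $F^{-1}(O)$ eventually have their boxes in $O$, and these boxes do not overlap. By \eqref{eq-energy},
\[
\int_{F^{-1}(O)}\sigma|\nabla g_\infty|^2\le\operatorname{Area}(O).
\]
So $F$ covers no open set twice. Hence $f$ is injective or constant, and in the second case $f=0$ because it is odd.

If $f$ is injective, each circle $\{t=s\}$, which has length $4\pi$, is mapped to a Jordan curve. So $f'$ has winding number $\pm1$ along it, and the mean of $\log|f'|$ over this circle is affine in $s$ with slope $\pm1/2$. By the Koebe distortion theorem, $\log|f'|$ oscillates by at most $C$ on the circle when $-4\le s\le T-1$. By \eqref{eq-doubling} with $l=4$ and Cauchy's estimate, $|f'|\le C$ on $\{t=T-2\}$. Hence $|f'|\le C\me^{T/2}$ on $\{-3\le t\le0\}$. Since $f$ is odd, the same bound holds for $|f|$. This is true for every subsequential limit, so for large $n$,
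\begin{equation}\label{eq-g}
|g|\le C\me^{T/2}\qquad\text{on }\{-3\le t\le0\}.
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Let $u$ be a harmonic spinor on $\Omega_0$ with $|u|\le1$. Let $\chi$ be a cutoff of energy at most $C$ which equals $1$ for $t\le-2$ and $0$ for $t\ge-1$. Write a bar for the average over the two ends of an edge. Summing over one lift of each edge,
\[
\lambda_1u(a)+\lambda_2u(b)=\langle dg,d(\chi u)\rangle-\langle du,d(\chi g)\rangle=\sum d\chi\,(\bar u\,dg-\bar g\,du).
\]
By \eqref{eq-cacc} and \eqref{eq-g}, the right side is at most $C\me^{T/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-arm}]
By Lemmas~\ref{lem-formula}--\ref{lem-lower}, for large $n$ the probability $\theta(e,W_T)$ lies between the two values $\me^{-3T/4\pm o(T)}\theta(e,W_0)$. The set $W_s$ lies between the sets of vertices in $\{t>s+1\}$ and $\{t>s\}$. So, by monotonicity and a shift of the endpoints by $1$, the same holds with the vertex sets of $\{t>T\}$ and $\{t>0\}$.

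Take $T=\log N$ so large that the error is less than $\eta T$. Use the coordinate $\log(Nz)$ if $e$ is inside the annulus and $-\log z$ if it is outside. If no $\delta$ worked, counterexamples with $\delta\to0$ would form an asymptotically Euclidean sequence, contradicting the above. Their duals would also form such a sequence, which gives the last assertion.
\end{proof}

\section{Applications to spanning forests}

In Section~\ref{sec-conn} we prove Theorem~\ref{thm-forest}(b) by a first moment bound. In Section~\ref{sec-tree} we find a large Cantor set in $\Sigma$ around which all scales are good. We use it to prove (a) in Section~\ref{sec-disc} and (c) in Section~\ref{sec-wired}.

\subsection{Connectivity for $\cc>16$}\label{sec-conn}

\begin{proof}[Proof of Theorem~\ref{thm-forest}(b)]
Since $Q^2>5/2$, we can choose $s$ and $\eta>0$ with $2-Q^2/2<s<3/4-\eta$. Take $N$ and $\delta$ from Theorem~\ref{thm-arm} with $\sigma=1$. By Lemma~\ref{lem-graded}, for $K$ large depending only on $\delta$, that theorem applies to $\cG_n(\Sq)$ for large $n$, at each fixed small scale around each singular point.

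Fix an edge $e$. The compact set $\Sigma\cap\Sq$ is at positive distance from $e$ and from $\partial\Sq$. Let $r_j=r_0N^{-j}$, where $10\Lambda r_0$ is less than this distance. By \eqref{eq-tail} and the Borel--Cantelli lemma, a.s.\ $\Sigma\cap\Sq$ is covered by $O(N^{sj})$ open disks of radius $r_j$ centered at singular points.

Fix $j$ and let $n$ be large. By \eqref{eq-mono} and $j$ applications of Theorem~\ref{thm-arm}, the path between the ends of $e$ in the UST of $\cG_n(\Sq)$ visits a given disk with probability at most $N^{-(3/4-\eta)j}$. Only finitely many vertices lie outside the disks. Letting $n\to\infty$, the ends of $e$ are connected in the FUSF with probability $1-O(N^{(s-3/4+\eta)j})$. Now let $j\to\infty$.
\end{proof}

\subsection{A tree of good squares}\label{sec-tree}

If $D$ is split, the tiles of $\cG(D)$ which rest on its horizontal midline form a finite simple path between two boundary tiles. We call it the \textbf{midline path}, and let $\kappa(D)>0$ be the product of the inverse degrees along it. The next lemma is in the spirit of the lower bound on the dimension of thick points \cite{HMP}.

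\begin{lem}\label{lem-tree}
Let $0<s<2-Q^2/2$, let $N$ be a sufficiently large power of $2$, let $k=\lceil N^s\rceil$, and let $\delta>0$. There is $\kappa>0$ such that, with probability tending to $1$ as $\ep\to0$, there are heavy $\delta$-good squares $D_w$, indexed by the finite words $w$ in $\{1,\dots,k\}$, with the following properties.
\begin{enumerate}[(i)]
\item $D_\emptyset$ lies in the interior of $\Sq$ and is compatible with $\Sq$.
\item $D_{w1},\dots,D_{wk}$ are disjoint squares of side $|D_w|/N$. They are compatible with $D_w$ and lie in the concentric square of side $|D_w|/4$.
\item All tiles in $D_w$ have side less than $|D_w|/N$, and $\kappa(D_w)\ge\kappa$ for all sufficiently long $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B_D$ be the disk of radius $2R_0|D|$ about $v_D$, and let $\mathfrak h_D$ be the harmonic extension to $B_D$ of the field outside. Let $A$ be a large absolute constant. Call $D$ a \textbf{seed of level $l$} if
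\[
|\mathfrak h_D+Q\log|D|-\log\ep-l|\le A\qquad\text{on }\tfrac12B_D .
\]
Condition on the field outside $B_D$, where $D$ is such a seed. After rescaling, the tiling of $D$ is built with $\ep=\me^{-l}$ from $\mathring h+u$. Here $\mathring h$ is a zero-boundary GFF, and $u$ is harmonic with $|u|\le A$ on the half disk.

Choose at least $cN^2$ descendants of side $|D|/N$ in the concentric square of side $|D|/4$, whose disks are disjoint and contained in $D$. For a large $L$ to be chosen and $l\ge L$, the \textbf{children} of $D$ are those chosen descendants which are seeds of level $l'=\max(l-1,L)$. Let $X$ be their number.

\medskip\noindent\emph{Step 1: many children.}
Suppose first that $u+l-l'=0$, and write $\PP_0$ for this law. A chosen descendant $D'$ is a child if the harmonic extension of $\mathring h$ in $B_{D'}$ is within $A$ of $Q\log N$ on $\frac12B_{D'}$. This extension has covariance $\log N+O(1)$ on $\frac34B_{D'}$. So it equals $(1+O(1/\log N))\xi$, where $\xi$ is its value at the center, plus an independent harmonic function of bounded variance. For $A$ large, $D'$ is therefore a child with probability at least $\frac12\PP[|\xi-Q\log N|\le1]=N^{-Q^2/2-o(1)}$.

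Fix $s'\in(s,2-Q^2/2)$. For large $N$ we have $\EE_0X\ge N^{s'}$ and $X\le N^2$. So there is $j$ such that $\pi_0=\PP_0[X\ge j]$ satisfies $j\pi_0\ge N^{s'}/(1+2\log N)$. In particular $\pi_0\ge N^{-2}$.

For general $u$, the function $u+l-l'$ agrees on the quarter disk with a compactly supported function of bounded energy. Let $\beta=(s'-s)/4$. By the Cameron--Martin theorem and H\"older's inequality,
\[
\PP[X\ge j]\ge c\,\pi_0^{1+\beta}\ge cN^{-2\beta}\pi_0=:4x .
\]
For large $N$ we have $jx\ge2k$, and hence $\PP[\operatorname{Bin}(j,x)\ge k]\ge1/2$.

\medskip\noindent\emph{Step 2: survival.}
Call a seed of level $l$ \textbf{sound} if it is $\delta$-good, if it and all its descendants of side at least $|D|/N$ have $M_h>\ep$, and if, in the case $l=L$, also $\kappa(D)\ge\kappa$. On the quarter disk, the laws of $\mathring h+u$ are uniformly absolutely continuous with respect to the law of $h$. By Proposition~\ref{prop-good}, we can choose $L$ and then $\kappa$ so that each seed of level $l\ge L$ is sound with conditional probability at least $1-x$.

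We claim that each seed of level at least $L$ is the root of a $k$-ary tree of sound seeds of depth $n$ with conditional probability at least $x$. This holds for $n=0$. Given the field outside the disks of the chosen descendants, the fields in these disks are independent. So by induction, with probability at least $4x\cdot\frac12$ there are $k$ children which are roots of trees of depth $n$. Subtracting the probability that the seed itself is not sound proves the claim for $n+1$. By K\"onig's lemma, there is an infinite tree with probability at least $x$.

\medskip\noindent\emph{Step 3: high probability.}
For $A$ large and $\ep$ small, a fixed square $D$ is a seed of level $\mathfrak h_D(v_D)+Q\log|D|-\log\ep\ge L$ with probability at least $1/2$. So it is the root of an infinite tree with probability at least $x/2$, and this event is determined by $h$ on $2B_D$. Take tiny squares near $q$ distinct interior points of $\Sq$. By mixing, the probability that none of them is a root is at most $(1-x/2)^q$ plus an arbitrarily small error. They are all compatible with $\Sq$ with probability tending to $1$. Let $q\to\infty$. Finally, the levels in a tree equal $L$ from some depth on, which gives (iii).
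\end{proof}

\subsection{Infinitely many components for $\cc<16$}\label{sec-disc}

\begin{proof}[Proof of Theorem~\ref{thm-forest}(a)]
Since $Q^2<5/2$, we can choose $s$ and $\eta>0$ with $3/4+3\eta<s<2-Q^2/2$. Take $N>100\Lambda$ large and then $\delta$ small, and fix a map for which the conclusion of Lemma~\ref{lem-tree} holds. From now on only the spanning trees are random. Constants may depend on the map and on $N$.

We re-index the tree so that the root has depth $-1$, and keep only the descendants of one of its children $D$, which has depth $0$. Let $r_j$ be the side of a square of depth $j$, divided by $16\Lambda$. For $\delta$ small, Theorem~\ref{thm-arm} applies between the radii $r_j$ and $r_{j+1}$ around each point of a square of depth $j+1$, in all sufficiently large finite subgraphs.

Fix a large depth $n$. Let $\cT$ be the UST of $\cG_m(D)$, where $m$ is large depending on $n$. In each square of depth $n$, choose an edge $e$ of the midline path nearest to the center, with position $z_e$. Let $A_e$ be the event that $e\in\cT$ and both components of $\cT\setminus e$ meet the outer face.

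\medskip\noindent\emph{Step 1: one-point bound.}
The edges not in $\cT$ form a UST of the dual graph. The event $A_e$ occurs exactly when the dual tree path between the two faces of $e$ passes through the outer face. Let $\theta_j(e)$ be the value of $\theta$ for the dual of $e$ and the set of faces at distance more than $r_j$ from $z_e$, computed in the corresponding finite subgraph for the root square. For $j\ge0$ it can equally be computed in $\cG_m(D)$.

Since $D\subset B_{r_{-1}}(z_e)$, monotonicity gives $\PP[A_e]\ge\theta_{-1}(e)$. By Theorem~\ref{thm-arm},
\begin{equation}\label{eq-one}
\PP[A_e]\ge N^{-(3/4+\eta)(j+1)}\,\theta_j(e),\qquad0\le j\le n .
\end{equation}
Also by monotonicity, $\theta_n(e)$ is at least the probability of the analog of $A_e$ for the UST of the square of depth $n$ containing $e$. That event occurs if this tree contains the midline path. By Wilson's algorithm, we get $\theta_n(e)\ge\kappa$.

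\medskip\noindent\emph{Step 2: two-point bound.}
Let $e\ne e'$ have their last common ancestor at depth $j$. The disks of radius $r_{j+1}$ about $z_e$ and $z_{e'}$ are disjoint and lie well inside $B_{r_{j-1}}(z_e)$.

On $A_e$, some edge of the outer face has its ends in different components of $\cT\setminus e$. So the tree path between them visits $B_{r_{j-1}}(z_e)$. The event that this happens for some edge of the outer face is determined by the edges with both ends outside that disk. The number of edges on the outer face does not depend on $m$. By \eqref{eq-mono} and Theorem~\ref{thm-arm}, the event has probability at most $CN^{-(3/4-\eta)j}$. (For $j\le1$ we simply omit this event.)

On $A_e\cap A_{e'}$, the dual paths for $e$ and $e'$ also leave their disks of radius $r_{j+1}$. Each of these two events is determined by the dual edges in its disk. Two applications of \eqref{eq-mono} to the dual tree, followed by \eqref{eq-one}, give
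\[
\PP[A_e\cap A_{e'}]\le CN^{-(3/4-\eta)j}\,\theta_{j+1}(e)\,\theta_{j+1}(e')\le CN^{(3/4+3\eta)j}\,\PP[A_e]\,\PP[A_{e'}].
\]
The final bound holds also for $e=e'$ and $j=n$, by \eqref{eq-one} and $\theta_n(e)\ge\kappa$.

\medskip\noindent\emph{Step 3: many separated edges.}
For a word $w$ of length at most $n$, let $Z_w=k^{-n}\sum_{e\subset D_w}1_{A_e}/\PP[A_e]$. With $\varrho=N^{3/4+3\eta}/k<1$, Step 2 gives
\[
\EE[Z_\emptyset]=1,\qquad\sum_{|w|=j}\EE[Z_w^2]\le C\sum_{i=j}^n\varrho^i\le C\varrho^j .
\]
So $\PP[Z_\emptyset\ge1/2]\ge2c$, where $c>0$ does not depend on $n$ or $m$. Given $q\in\mathbb N$, choose $j$ so large that $\PP[\max_{|w|=j}Z_w>1/(2q)]\le c$. With probability at least $c$, there are then $q$ distinct squares of depth $j$, each containing a chosen edge $e$ for which $A_e$ occurs.

Let $V$ be the finite set of tiles in $D$ which meet $\partial D$ or the boundary of a square of depth $j$. Removing the $q$ edges from $\cT$ leaves $q+1$ components, and each of them meets $V$. Indeed, a component which missed $V$ would lie in one square of depth $j$. It would then be adjacent to just one removed edge $e$, and so would be a component of $\cT\setminus e$. This contradicts $A_e$.

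A fixed finite set of edges $E$ contains none of the chosen edges when $n$ is large. So with probability at least $c$, the set $V$ meets more than $q$ components of $\cT\cap E$. Let $m\to\infty$, then let $E$ increase to all edges, and then let $q\to\infty$. We conclude that the FUSF of $\cG(D)$ has infinitely many components with probability at least $c$.

\medskip\noindent\emph{Step 4: back to the whole map.}
The graph $\cG(D)$ and its complement in $\cG^\ep$ are connected, and they are joined by finitely many edges. Keep one of these edges. Each of the others lies on a cycle which crosses $\partial D$ only at that edge and the kept one. An edge on a cycle of length $l$ is absent from the UST with probability at least $1/l$. Deleting the other edges one at a time, we see that they are all absent from the UST of $\cG_m(\Sq)$ with probability bounded below uniformly in $m$. On this event, the restriction of the tree to $D$ is a UST.

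Hence the FUSF of $\cG^\ep$ has infinitely many components with positive probability. This is a tail event, and the FUSF has trivial tail \cite[Theorem 8.3]{BLPS}.
\end{proof}

\subsection{Transience and the wired forest}\label{sec-wired}

\begin{proof}[Proof of Theorem~\ref{thm-forest}(c)]
Take a tree as in Lemma~\ref{lem-tree}, with $k\ge2$. Choose a uniform infinite word, and a uniform point in each of the corresponding squares. Join consecutive points by a horizontal and a vertical segment. These segments a.s.\ avoid $\Sigma$, so they give a path in $\cG(D_\emptyset)$ which leaves every finite set.

For $|w|=j$, the $j$th pair of segments uses an edge $e$ of $\cG(D_w)$ with probability at most $Ck^{-j}\ell(e)/|D_w|$. The squares of these probabilities sum to at most $Ck^{-j}$ over all such $w$ and $e$. So the expected flow has finite energy. This remains true if we condition on the first tile, so $\cG(D_\emptyset)$ is transient. The same argument applies to every $\cG(D_w)$.

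Each $\cG(D_w)$ has finitely many boundary tiles. So it contains a vertex from which the walk on $\cG^\ep$ stays in $D_w$ forever with positive probability. Run Wilson's algorithm rooted at infinity \cite[Theorem 5.1]{BLPS} from these vertices, for $|w|=j$. With positive probability, the WUSF has at least $k^j$ components. The number of components of the WUSF is a.s.\ constant \cite[Theorem 9.4]{BLPS}, so it is infinite.
\end{proof}

\end{document}
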